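\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nH}[1]{\lVert #1\rVert_{H}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{Parallel Sampling from Non-smooth Log-Concave Distributions:\\ Algorithms and Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sampling from log-concave distributions with non-smooth potentials is a basic task in Bayesian statistics and private optimization. We study the density proportional to $\exp(-f(x)-\frac{\mu}{2}|x|^2)$ on $\R^d$, where $f$ is convex and $G$-Lipschitz, and ask how many adaptive rounds are needed if each round may query $f$ at polynomially many points. We determine this number up to logarithmic factors in high dimensions. Combining Parisi--Sourlas dimensional reduction with annealing and ball acceleration, we show that $\widetilde{\cO}\bigl((G^2/\mu)^{1/3}\bigr)$ rounds suffice to sample and to estimate the normalizing constant. The best published dimension-free bound we know of is $\widetilde{\cO}(G^2/\mu)$. We also prove that $\widetilde\Omega\bigl((G^2/\mu)^{1/3}\bigr)$ rounds are necessary for both tasks, even when the target is nearly isotropic and its mean and mode are known.
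\end{abstract}

\tableofcontents

\section{Introduction}

Given a convex, $G$-Lipschitz function $f:\R^d\to\R$ and a number $\mu>0$, consider the distribution and normalizing constant
\begin{equation}\label{e:target}
\rho(\mathrm dx)=\frac1Z\,e^{-f(x)-\frac\mu2|x|^2}\ud x,\qquad Z=\int_{\R^d}e^{-f(x)-\frac\mu2|x|^2}\ud x .
\end{equation}
This is the posterior for a Gaussian prior and a Lipschitz loss, such as the hinge loss. It is also the unconstrained form of the regularized exponential mechanism \cite{GLL22}, and it is the distribution drawn in each step of the proximal sampler \cite{LST21} for a Lipschitz potential. It can be sampled with $\widetilde\cO(G^2/\mu)$ queries in any dimension \cite{GLL22,FYC23}, but these algorithms make their queries one after another.

When many processors are available, the relevant cost is the number of \emph{rounds}. In each round the algorithm submits polynomially many points and then receives all the answers. For smooth, well-conditioned potentials, logarithmically many rounds are necessary and sufficient \cite{ZS25,Dog26}. The known parallel samplers pay for the condition number, however, and in \eqref{e:target} the condition number may be infinite. To our knowledge, the literature contains neither a dimension-free parallel speedup for \eqref{e:target} nor a polynomial lower bound at constant accuracy for well-rounded targets.

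In this paper we show that the number of rounds is $(G^2/\mu)^{1/3}$, up to logarithmic factors. Rescaling $x$ replaces $(G,\mu)$ by $(G/\sqrt\mu,1)$, so we state the results for $\mu=1$.

\begin{theorem}[Upper bound]\label{t:ub}
Let $f:\R^d\to\R$ be convex and $G$-Lipschitz with $G\ge1$, and let $0<\ep\le\frac12$. Each of the following tasks can be solved in $\cO\bigl(G^{2/3}\log^{8/3}\frac{dG}{\ep}\bigr)$ rounds, with $\mathrm{poly}(d,G,1/\ep)$ evaluations of $f$ and real arithmetic operations in total.
\begin{enumerate}
\item Output a point whose law is within $\ep$ of $\rho$ in total variation.
\item Estimate $Z$ within a factor $1\pm\ep$ with probability at least $3/4$.
\end{enumerate}
\end{theorem}

The algorithm runs no Markov chain. It reads a sample off the minimizer of a random convex program, whose unknown is a map from a two-dimensional torus to $\R^d$. We solve this program for a sequence of smoothings of $f$. The main point is that the Gibbs law of the minimizers forces consecutive minimizers to be close: their distance is $\widetilde\cO(G)$ times the radius that one round of queries can explore, in every dimension. An accelerated method covers this distance in $\widetilde\cO(G^{2/3})$ rounds.

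The exponent $2/3$ cannot be improved.

\begin{theorem}[Lower bound]\label{t:lb}
There is a constant $c>0$ with the following property. Let $G,Q\ge2$ and $D=\lfloor c\,G^{2/3}/\log^{4/3}(GQ)\rfloor$, and suppose $D\ge100$. Consider randomized algorithms that make at most $Q$ queries per round to any local oracle for a convex $G$-Lipschitz $f$.
\begin{enumerate}
\item If $d\ge G^{4/3}$, then at least $D$ rounds are needed to sample from $\rho$ within total variation $1/2$, and also to estimate $Z$ within a factor $2$ with probability $3/4$.
\item If $d\ge4G^2$, the same holds under the promise that $f$ is even and $\frac13I\preceq\Cov(\rho)\preceq I$.
\end{enumerate}
\end{theorem}

The first part is close to known lower bounds for optimization. In the second part, the mean and the mode are both $0$ and the target is already rounded, so the difficulty lies in sampling itself. Taking $G=\sqrt d/2$ shows that nearly isotropic log-concave distributions can require $\widetilde\Omega(d^{1/3})$ rounds. By Theorem~\ref{t:ub}, this is tight for targets of the form \eqref{e:target} with $G=\cO(\sqrt d)$.

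\subsection{Notation and Assumptions}

The letter $C$ denotes a universal constant that may change from line to line. Tildes in $\widetilde\cO$ and $\widetilde\Omega$ hide powers of $\Lambda=\log(dG/\ep)$. We write $|x|$ for the Euclidean norm, $\lVert A\rVert$ for the operator norm, $\gamma$ for the standard Gaussian measure, and $W_2$ for the quadratic Wasserstein distance. Throughout, $\mu=1$ and $G\ge1$. In the algorithms we subtract a constant so that $f(0)=0$.

An oracle is \emph{local} if its answers at $x$ coincide for any two functions that agree near $x$. Values, subdifferentials and higher derivatives are examples. Our algorithm uses only values. Computation between rounds is not counted in the number of rounds.

\subsection{Roadmap}

Section~\ref{s:related} reviews earlier work. Section~\ref{s:anneal} defines the random convex programs and bounds the distance between their minimizers. Section~\ref{s:alg} gives the algorithm, and Section~\ref{s:lb} gives the hard instances. The appendices contain the full proofs.

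\section{Related works}\label{s:related}

For \eqref{e:target}, the closest algorithmic result is that of Gopi, Lee and Liu \cite{GLL22}, who implement the proximal sampler of \cite{LST21} with $\widetilde\cO(G^2/\mu)$ value queries. Fan, Yuan and Chen \cite{FYC23} obtain the same order with subgradients. The result of \cite{GLL22} also covers constraints and stochastic evaluations, which we do not treat. Our algorithm takes the cube root of their number of rounds, at the price of a larger polynomial number of queries.

Parallel samplers for smooth potentials are mostly based on Picard iteration for Langevin dynamics \cite{SL19,ACV24,ZS25}, and their round bounds are at least linear in the condition number. Zhou, Wang and Sugiyama \cite{ZWS25} prove a lower bound of $\widetilde\Omega(d)$ rounds at exponentially small error. At constant error and fixed condition number, Dogariu \cite{Dog26} proves the sharp bound $\Omega(\log d)$. Kou and Wang \cite{KW26} prove an $\widetilde\Omega(d^{1/3})$ bound for diffusion sampling of nearly isotropic Gaussian mixtures. Their oracle returns approximate scores, whereas ours is exact and our targets are log-concave.

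Parallel convex optimization goes back to Nemirovski \cite{Nem94}. Bubeck, Jiang, Lee, Li and Sidford \cite{BJLLS19} strengthened his lower bound by adding a ``wall'' to his function. They also minimized a $1$-Lipschitz convex function on the unit ball to error $\ep$ in $\widetilde\cO(d^{1/3}\ep^{-2/3})$ rounds, using Gaussian smoothing and Monteiro--Svaiter acceleration \cite{MS13}. Carmon et al.\ developed this into acceleration with a ball oracle \cite{CJJ20} and into reweighted gradient estimators \cite{CJJ23}. Lemmas~\ref{l:ball}, \ref{l:accel} and~\ref{l:chain} below adapt these techniques. Their lower bounds imply that minimizing $f(x)+\frac12|x|^2$ to constant error takes about $G^2$ rounds in high dimensions. Thus sampling needs far fewer rounds than minimizing the same potential.

Drawing samples by solving randomly perturbed optimization problems is known as perturb-and-MAP \cite{PY11}. The exact identity we use is the dimensional reduction of Parisi and Sourlas \cite{PS79}. It was proved for convex potentials by Albeverio, De Vecchi and Gubinelli \cite{ADG20}, building on Klein, Landau and Perez \cite{KLP84}. Apart from textbook inequalities, their theorem is the only result we use without proof.

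\section{Dimensional Reduction and Annealing}\label{s:anneal}

We anneal the amount of smoothing. For $t>0$ let $\sigma_t=\sqrt{1-e^{-2t}}$, and define
\[
f_t(x)=\E_{W\sim\gamma}\,f(e^{-t}x+\sigma_tW),\qquad \rho_t(\mathrm dx)\propto e^{-f_t(x)}\gamma(\mathrm dx).
\]
The function $f_t$ is smooth, convex and $G$-Lipschitz, and $\lVert\nabla^2f_t\rVert\le G/\sigma_t$. Dimensional reduction (Theorem~\ref{t:adg}) says that if $\xi$ is an $\R^d$-valued white noise on the plane, then the equation
\begin{equation}\label{e:spde}
(1-\Delta)Y+\nabla f_t(Y)=\sqrt{4\pi}\,\xi
\end{equation}
has a solution with $Y(z)\sim\rho_t$ for every $z\in\R^2$. Equation \eqref{e:spde} is the optimality condition of a convex functional, which we now truncate to finite dimension.

Fix $S\ge8$ and an integer $K\ge1$, and let $\T=(\R/S\mathbb Z)^2$. Let $(e_k)_{k\in\mathbb Z^2}$ be the real orthonormal Fourier basis of $L^2(\T)$, so that $(1-\Delta)e_k=\lambda_ke_k$ with $\lambda_k=1+4\pi^2|k|^2/S^2$. Let $H$ be the space of maps $\phi=\sum_{|k|_\infty\le K}\hat\phi_ke_k$ with $\hat\phi_k\in\R^d$, equipped with the norm
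\[
\nH{\phi}^2=\int_\T\bigl(|\phi|^2+|\nabla\phi|^2\bigr)=\sum_k\lambda_k|\hat\phi_k|^2 .
\]
Since $\sum_{|k|_\infty\le K}e_k(z)^2/\lambda_k=S^{-2}\sum_{|k|_\infty\le K}\lambda_k^{-1}\le2+\log K$, Cauchy--Schwarz gives
\begin{equation}\label{e:sup}
\sup_z|\phi(z)|\le c_K\nH{\phi},\qquad c_K=\sqrt{2+\log K}.
\end{equation}
Draw independent $\xi_k\sim\gamma$, and set
\begin{equation}\label{e:prog}
b=\sqrt{4\pi}\sum_{|k|_\infty\le K}\lambda_k^{-1}\xi_ke_k,\qquad
\Phi_t(\phi)=\frac12\nH{\phi-b}^2+\int_\T f_t(\phi(z))\ud z .
\end{equation}
The function $\Phi_t$ is $1$-strongly convex and $(1+G/\sigma_t)$-smooth on $H$. Let $\phi_t$ be its minimizer. The same $b$ is used for every $t$. Pairing the optimality condition with $\phi_t-b$ gives
\begin{equation}\label{e:start}
\nH{\phi_t-b}\le GS .
\end{equation}
The following four lemmas are proved in Appendix~\ref{a:anneal}.

\begin{lemma}[Finite program]\label{l:finite}
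For every $t>0$, the law of $\phi_t(z)$ does not depend on $z$, and
\[
W_2\bigl(\mathrm{law}(\phi_t(0)),\rho_t\bigr)^2\le C(d+G^2)S^4\bigl(e^{-S/4}+K^{-1}\bigr).
\]
\end{lemma}

Set $\eta=(\ep/(dG))^{C_0}$ for a large constant $C_0$. We fix $S=\Theta(\Lambda)$ and $K=\lceil e^{S/4}\rceil$ so that $S\ge\max\{256,\log(1/\eta)\}$ and the distance in Lemma~\ref{l:finite} is at most $\eta$. Then $H$ has polynomial dimension and $c_K=\cO(\sqrt\Lambda)$.

At an individual point, $f_t$ and $f_{2t}$ can differ by about $G\sqrt{td}$. Under a Gibbs measure, their mean difference is free of $d$.

\begin{lemma}[Mean smoothing error]\label{l:bias}
For all $r>0$ and $0<s\le t$, we have $|\E_{\rho_r}(f_t-f_s)|\le(t-s)G^2$.
\end{lemma}

By Lemma~\ref{l:finite}, the expected difference between two objectives at either minimizer is, up to a small error, $S^2$ times such a mean. Strong convexity turns this into a bound on distance, which is our main estimate.

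\begin{lemma}[Consecutive minimizers]\label{l:stable}
If $t\ge1/(2G^2)$, then $\nH{\phi_{2t}-\phi_t}\le3SG\sqrt t$ with probability at least $1-\eta$.
\end{lemma}

We use the levels $t_j=2^{-j}$ for $0\le j\le J=\lceil\log_2G^2\rceil$. The last one is close enough to $\rho$ for importance sampling.

\begin{lemma}[Last level]\label{l:last}
For every $t>0$, we have $\E_{\rho_t}\bigl[(\mathrm d\rho/\mathrm d\rho_t)^2\bigr]\le e^{9tG^2/4}$.
\end{lemma}

\section{Sampling using Multilevel Ball Acceleration}\label{s:alg}

Gaussian samples around one point can be reweighted to evaluate $f_t$ anywhere within distance $\sigma_t$ of it. By \eqref{e:sup}, one round therefore reveals $\Phi_t$ on a ball in $H$ of radius $r_t=\sigma_t/c_K$. For a convex function $\Phi$ on a Euclidean space and a radius $r$, define the \emph{ball step}
\[
\mathrm{step}(y,\alpha)=\operatorname*{argmin}_{\lVert x-y\rVert\le r}\Bigl\{\Phi(x)+\frac{\lVert x-y\rVert^2}{2\alpha}\Bigr\}.
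\]

\begin{lemma}[One round]\label{l:ball}
Let $\Phi=\Phi_t$ and $r=r_t$. With probability $1-\zeta$, one round of value queries to $f$ yields $\mathrm{step}(y,\alpha)$ to within distance $\delta$. The numbers of queries and operations are polynomial in $d$, $G$, $S$, $K$, $\nH{y-b}$, $1/\alpha$, $1/\delta$ and $1/\zeta$.
\end{lemma}

\begin{lemma}[Acceleration, after \cite{MS13,CJJ20}]\label{l:accel}
Let $\Phi$ be $1$-strongly convex and $L$-smooth, with minimizer $x^*$. Suppose $\lVert x_0-x^*\rVert\le R$ and $0<\theta\le r\le R$. A point within $\theta$ of $x^*$ can be found using
\[
\cO\Bigl(\bigl(\tfrac Rr\log\tfrac{2LR}{\theta}\bigr)^{2/3}\Bigr)
\]
batches of ball steps, each computed to accuracy $\delta$. The batch size, $1/\alpha$ and $\theta/\delta$ are at most $\mathrm{poly}(2LR/\theta)$. Every center $y$ satisfies $\lVert y-x^*\rVert\le2R\sqrt L$.
\end{lemma}

\subsection{Insufficiency of a Single Level}

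Suppose we minimize $\Phi_{t_J}$ directly, starting from $b$. The distance \eqref{e:start} is $\widetilde\cO(G)$ and the radius is about $1/G$, so Lemma~\ref{l:accel} gives $\widetilde\cO(G^{4/3})$ rounds.

Intermediate levels do not by themselves give the right bound. With the pointwise smoothing error $G\sqrt{td}$, strong convexity bounds the distance between consecutive minimizers by about $(G\sqrt{td})^{1/2}$. At the last level this leads to $\widetilde\cO(G^{2/3}d^{1/6})$ rounds.

\subsection{Multilevel Ball Acceleration}

By Lemma~\ref{l:stable}, the distance at level $j$ is $\cO(SG\sqrt{t_j})$, while the radius is $\Omega(\sqrt{t_j}/c_K)$. Their ratio is $\cO(G\Lambda^{3/2})$ at every level. Each level thus costs $\cO(G^{2/3}\Lambda^{5/3})$ rounds, and there are $\cO(\Lambda)$ levels. This gives Algorithm~\ref{alg}.

\begin{algorithm}[h]
\caption{Multilevel ball acceleration for sampling}\label{alg}
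\begin{algorithmic}[1]
\REQUIRE Value oracle for a convex $G$-Lipschitz function $f$; accuracy $\ep$.
\ENSURE A point whose law is within $\ep$ of $\rho$.
\FOR{$i=1,\dots,N=\lceil1000/\ep^2\rceil$, independently and in parallel}
\STATE Draw $b$ as in \eqref{e:prog}, and set $\phi\gets b$.
\FOR{$j=0,\dots,J$}
\STATE Replace $\phi$ by the output of Lemma~\ref{l:accel} for $\Phi_{t_j}$, with $x_0=\phi$, $R=4SG\sqrt{t_j}$, $r=r_{t_j}$ and $\theta=\eta/c_K$. Compute the ball steps by Lemma~\ref{l:ball}.
\ENDFOR
\STATE Set $X_i\gets\phi(0)+\sqrt\eta\,W_i$, where $W_i\sim\gamma$.
\STATE In one round, compute a Monte Carlo estimate $w_i$ of $\exp(f_{t_J}(X_i)-f(X_i))$.
\ENDFOR
\RETURN $X_i$ with probability proportional to $w_i$.
\end{algorithmic}
\end{algorithm}

\subsection{Technical Issues}

Three details need attention. First, the method of \cite{CJJ20} uses exact gradients, which we do not have. We therefore prove Lemma~\ref{l:accel} directly, with a parallel grid search in place of their binary search. Second, Lemma~\ref{l:finite} controls $W_2$ only, and the small Gaussian added to $X_i$ converts this to total variation. Third, our tail bound for $\nH{\phi_{2t}-\phi_t}$ is not strong enough when $t\ll G^{-2}$. This is why we stop at $t_J$ and finish by importance resampling. Appendix~\ref{a:alg} gives the details and proves Theorem~\ref{t:ub}.

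\section{Lower Bound on the Number of Rounds}\label{s:lb}

We hide $D$ directions in an auxiliary space $\R^k$ so that each round reveals only one of them. We then pull this construction back to $\R^d$. Set
\[
k=\lceil10^4D^2\log(400D^2Q)\rceil,\qquad\tau=\frac1{48D},\qquad\beta=\frac{G}{24\sqrt D}.
\]
If the constant $c$ in Theorem~\ref{t:lb} is small enough, then $D^{3/2}\le G$ and
\begin{equation}\label{e:budget}
192\,k\log k\le G\sqrt D\le G^{4/3},\qquad\text{so that}\qquad\beta D/4\ge2k\log k .
\end{equation}

\paragraph{The hidden chain.}
Let $v_1,\dots,v_D$ be uniformly random orthonormal vectors in $\R^k$. Define
\begin{equation}\label{e:h}
h(y)=\max_{g,p}\Bigl\{\ip gy+\sum_{l=1}^Dp_l\bigl(\ip{v_l}y+2D-l\bigr)-\frac D2|g|^2-\frac18|p|^2\Bigr\},
\end{equation}
where $g\in\R^k$ and $p\in\R^D$ range over
\[
p\ge0,\qquad|g|+\sum_lp_l\le1,\qquad|\ip g{v_l}|\le\tau\ \text{ for all }l.
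\]
The variables $p$ produce Nemirovski's chain \cite{Nem94}. The variable $g$ produces a wall in the sense of \cite{BJLLS19}, which makes distant queries uninformative. Let $h'$ be defined in the same way with $v_D$ replaced by $0$, and let $y^*=-2D\sum_lv_l$.

\begin{lemma}\label{l:chain}
The functions $h$ and $h'$ have the following properties.
\begin{enumerate}
\item Each is a maximum of affine functions with slopes of norm at most $1$. Each is differentiable and satisfies $h(y+w)\le h(y)+\ip{\nabla h(y)}w+\frac12w^\top Mw$, where $M=I/D+4\sum_lv_lv_l^\top$.
\item We have $h(y)\le D/4$ whenever $|y-y^*|\le D/5$, and $h'\ge D/2$ everywhere.
\item Let $F:\R^d\to\R^k$ and $u:\R^d\to\R$ be continuous and independent of the $v_l$. Run an algorithm with $D-1$ rounds of $Q$ local queries on $f=\beta h\circ F+u$ and on $f'=\beta h'\circ F+u$, with the same random bits. With probability at least $0.99$, the two runs coincide, and if they output a point $x$, then $h(F(x))\ge D/2$.
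\end{enumerate}
\end{lemma}

For the first part of Theorem~\ref{t:lb}, it is enough to take $F(x)=\sqrt D\,(x_1,\dots,x_k)$ and $u=0$. Almost all of the mass then lies in $\{h\circ F<D/2\}$, which the algorithm does not reach.

\paragraph{An isotropic embedding.}
For the second part we use quadratic features. Let $A_1,\dots,A_k$ be $d\times d$ matrices with independent standard Gaussian entries, and put
\begin{equation}\label{e:features}
F(x)=\sqrt{\frac Dd}\,\Bigl(\frac{x^\top A_ix}{|x|}\Bigr)_{i\le k},\qquad F(0)=0,\qquad u(x)=\frac G2|x|.
\end{equation}
The features are even, so the mean and the mode carry no information. The term $u$ restores convexity. The quadratic penalties in \eqref{e:h} keep the variance bounded below in every direction.

\begin{lemma}\label{l:embed}
Let $d\ge4G^2$, let $F$ and $u$ be as in \eqref{e:features}, and let $\nu\propto e^{-u}\gamma$. With probability at least $0.98$, both of the following hold.
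\begin{enumerate}
\item The functions $f$ and $f'$ are even, convex and $G$-Lipschitz. Both target distributions have covariance between $\frac13I$ and $I$.
\item $\nu\{x:|F(x)-y^*|\le D/5\}\ge\frac38e^{-k\log k}$.
\end{enumerate}
\end{lemma}

Appendix~\ref{a:lb} proves these lemmas and Theorem~\ref{t:lb}.

\section{Conclusion and Future Work}

We showed that sampling from \eqref{e:target} and estimating its normalizing constant both take $\widetilde\Theta((G^2/\mu)^{1/3})$ rounds of polynomially many queries, whenever $d\ge(G^2/\mu)^{2/3}$. The upper bound holds in every dimension, but we make no claim of optimality below this threshold.

We did not optimize the number of queries, and it would be useful to know the smallest batch size that permits the optimal number of rounds. Another direction is to replace the Gaussian factor by a known strongly log-concave measure, such as a Gaussian restricted to a convex set. This would require a substitute for Lemma~\ref{l:bias}.

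\appendix

\section{Proofs for Dimensional Reduction and Annealing}\label{a:anneal}

\begin{proof}[Proof of Lemma~\ref{l:finite}]
Translations of $\T$ preserve $H$, its norm and the law of $b$. Since the minimizer is unique, the law of $\phi_t(z)$ does not depend on $z$. We bound the distance by coupling three fields.

\paragraph{The plane.} Apply Theorem~\ref{t:adg} with $m^2=\frac12$ and
\[
V(y)=\tfrac14|y|^2+\tfrac1{4\pi}f_t(\sqrt{4\pi}\,y)+\mathrm{const},
\]
where the constant makes $V$ positive. Multiplying the solution by $\sqrt{4\pi}$ gives a continuous solution $Y$ of \eqref{e:spde} with $Y(z)\sim\rho_t$ for all $z$. By Lemma~\ref{l:tools}, $\E|Y(z)|^2\le2d+G^2$.

\paragraph{The torus.} Identify $\T$ with the square $U=(-S/2,S/2)^2$ up to a null set, and take $\xi_k=\int_Ue_k\,\mathrm d\xi$ for all $k\in\mathbb Z^2$. The series $b^\infty=\sqrt{4\pi}\sum_k\lambda_k^{-1}\xi_ke_k$ converges in $L^2$ and solves $(1-\Delta)b^\infty=\sqrt{4\pi}\,\xi$ in $U$ in the sense of distributions. Summing $\lambda_k^{-2}$ gives
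\begin{equation}\label{e:tail}
\E\lVert b^\infty\rVert_{L^2}^2\le CdS^2,\qquad\E\lVert b^\infty-b\rVert_{L^2}^2\le CdS^4/K^2 .
\end{equation}
Let $\psi^\infty$ minimize
\[
\mathcal E(\psi)=\frac12\nH\psi^2+\int_\T f_t(b^\infty+\psi)
\]
over the whole Sobolev space $H^1(\T;\R^d)$. As in \eqref{e:start}, $\nH{\psi^\infty}\le GS$. By the Euler--Lagrange equation, $\phi^\infty=b^\infty+\psi^\infty$ solves \eqref{e:spde} in $U$.

The difference $w=\phi^\infty-Y$ satisfies $\E\int_U|w|^2\le CS^2(d+G^2)$ and
\[
(1-\Delta)w=-\bigl(\nabla f_t(\phi^\infty)-\nabla f_t(Y)\bigr)\quad\text{in }U.
\]
The right side is bounded, so $w\in H^2_{\rm loc}(U)$. By convexity, its inner product with $w$ is nonpositive. Test the equation against $\chi^2w$, where $\chi(z)=(e^{-|z|/2}-e^{-S/8})_+$. Using $\ip{\nabla w}{\nabla(\chi^2w)}=|\nabla(\chi w)|^2-|\nabla\chi|^2|w|^2$, we get
\[
\int\chi^2|w|^2\le\int|\nabla\chi|^2|w|^2\le\frac12\int\chi^2|w|^2+\frac12e^{-S/4}\int_U|w|^2 .
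\]
On the unit disc $\chi\ge1/5$. Hence
\begin{equation}\label{e:torus}
\E\int_{|z|\le1}|w|^2\le C(d+G^2)S^2e^{-S/4}.
\end{equation}

\paragraph{The truncation.} Let $\omega=\lVert b^\infty-b\rVert_{L^2}$, and let $P$ be the Fourier projection onto $H$. Replacing $b^\infty$ by $b$ changes $\mathcal E$ by at most $GS\omega$ at every $\psi$, and $\phi_t-b$ minimizes the changed functional over $H$. Also, $\nH{P\psi^\infty}\le\nH{\psi^\infty}$ and $\lVert\psi^\infty-P\psi^\infty\rVert_{L^2}\le GS^2/K$. Therefore
\[
\mathcal E(\phi_t-b)\le\mathcal E(P\psi^\infty)+2GS\omega\le\mathcal E(\psi^\infty)+G^2S^3/K+2GS\omega .
\]
Strong convexity of $\mathcal E$ and \eqref{e:tail} now give $\E\lVert\phi_t-\phi^\infty\rVert_{L^2}^2\le C(d+G^2)S^4/K$.

For each $z$, the pair $(\phi_t(z),Y(z))$ is a coupling of the two laws in the lemma. Averaging over the unit disc and using \eqref{e:torus} completes the proof.
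\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:bias}]
We have $\partial_tf_t=\Delta f_t-\ip x{\nabla f_t}$. Gaussian integration by parts gives
\[
\frac{\mathrm d}{\mathrm dt}\E_\gamma[e^{-f_r}f_t]=\E_\gamma\bigl[e^{-f_r}\ip{\nabla f_r}{\nabla f_t}\bigr].
\]
The right side is at most $G^2\,\E_\gamma e^{-f_r}$ in absolute value. Divide by $\E_\gamma e^{-f_r}$ and integrate from $s$ to $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:stable}]
By strong convexity, both $\Phi_{2t}(\phi_t)-\Phi_{2t}(\phi_{2t})$ and $\Phi_t(\phi_{2t})-\Phi_t(\phi_t)$ are at least $\frac12\nH{\phi_{2t}-\phi_t}^2$. When we add them, the quadratic terms cancel. With $g=f_{2t}-f_t$, this gives
\[
\nH{\phi_{2t}-\phi_t}^2\le\int_\T\bigl[g(\phi_t(z))-g(\phi_{2t}(z))\bigr]\ud z .
\]
The function $g$ is $2G$-Lipschitz. By Lemmas~\ref{l:finite} and~\ref{l:bias},
\[
\E\nH{\phi_{2t}-\phi_t}^2\le S^2\bigl(\E_{\rho_t}g-\E_{\rho_{2t}}g+4G\eta\bigr)\le S^2(2tG^2+4G\eta)\le4S^2G^2t,
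\]
where we used $4G\eta\le1\le2tG^2$.

Each minimizer is a proximal map applied to $b$, so it is $1$-Lipschitz in $b$. The map $(\xi_k)\mapsto b\in H$ is $\sqrt{4\pi}$-Lipschitz. Thus $\nH{\phi_{2t}-\phi_t}$ is an $8$-Lipschitz function of a standard Gaussian vector. With probability $1-\eta$, it is at most
\[
2SG\sqrt t+8\sqrt{2\log(1/\eta)} .
\]
By the choice of $S$, the last term is at most $8\sqrt{2S}\le S/\sqrt2\le SG\sqrt t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:last}]
Let $Y,W\sim\gamma$ be independent, and let $s^2=(1-e^{-t})/2\le t/2$. Put $X^\pm=\sqrt{1-s^2}\,Y\pm sW$. These are standard Gaussian vectors with correlation $e^{-t}$, so $f_t(X^+)=\E[f(X^-)\mid X^+]$.

Given $Y$, the variables $f(X^+)$ and $f(X^-)$ have the same mean $m(Y)$. Moreover, $f(X^-)-2f(X^+)$ is $3sG$-Lipschitz in $W$. Jensen's inequality, Gaussian concentration, and Jensen's inequality again give
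\[
\E_\gamma e^{f_t-2f}\le\E\,e^{f(X^-)-2f(X^+)}\le e^{9s^2G^2/2}\,\E\,e^{-m(Y)}\le e^{9tG^2/4}\,\E_\gamma e^{-f}.
\]
The second moment in the lemma equals $\E_\gamma e^{-f_t}\cdot\E_\gamma e^{f_t-2f}/(\E_\gamma e^{-f})^2$. Since $\E_\gamma e^{-f_t}\le\E_\gamma e^{-f}$ by Jensen's inequality, the claim follows.
\end{proof}

\section{Proofs for Multilevel Ball Acceleration}\label{a:alg}

\subsection{Ball steps in one round}

\begin{proof}[Proof of Lemma~\ref{l:ball}]
Let $\nH{\phi-y}\le r_t$. For $z\in\T$, put $x=e^{-t}y(z)$ and $w=e^{-t}(\phi(z)-y(z))/\sigma_t$. By \eqref{e:sup}, $|w|\le1$. Shifting the Gaussian variable gives
\[
f_t(\phi(z))=f(x)+\E_W\Bigl[\bigl(f(x+\sigma_tW)-f(x)\bigr)e^{\ip wW-|w|^2/2}\Bigr].
\]
Differentiating, we find $\nabla f_t(\phi(z))=\E_W\,v$, where
\[
v=\frac{e^{-t}}{\sigma_t}\bigl(f(x+\sigma_tW)-f(x)\bigr)(W-w)\,e^{\ip wW-|w|^2/2}.
\]
The Lipschitz bound on $f$ and one more shift give
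\[
\E_W|v|^2\le G^2e^{|w|^2}\,\E\bigl[|W+2w|^2|W+w|^2\bigr]\le CG^2d^2 .
\]
Let $\kappa_z=\sum_{|k|_\infty\le K}\lambda_k^{-1}e_k(z)e_k$. This function represents evaluation at $z$, and its norm is at most $c_K$. If $z$ is uniform on $\T$, then
\[
\phi-b+\frac{\phi-y}\alpha+S^2\kappa_zv
\]
is an unbiased estimate of the gradient in $H$ of the objective that defines $\mathrm{step}(y,\alpha)$. Its second moment is at most $B^2$, where $B=C(\nH{y-b}+1+1/\alpha+S^2c_KGd)$.

The two query points $x$ and $x+\sigma_tW$ do not depend on $\phi$. So we can draw $n$ independent pairs $(z,W)$ and make all $2n$ queries in one round. We then run $n$ steps of projected stochastic gradient descent on the ball, using a fresh pair at each step. The averaged iterate has expected suboptimality at most $Cr_tB/\sqrt n$. By $1$-strong convexity and Markov's inequality, $n=CB^2/(\delta^4\zeta^2)$ suffices.
\end{proof}

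\subsection{Acceleration with inexact steps}

\begin{proof}[Proof of Lemma~\ref{l:accel}]
We maintain a number $A$ and points $x,v$, initially $A=1/L$ and $x=v=x_0$. Set
\[
\bar A=\frac{4R^2}{\theta^2},\qquad a_0=\frac r{48RL^{3/2}} .
\]
In one iteration, for every $a\in\{a_0,2a_0,\dots,\lceil\bar A/a_0\rceil a_0\}$, put
\[
A'=A+a,\qquad\alpha=\frac{a^2}{A'},\qquad y=\frac{Ax+av}{A'},
\]
and compute a point $x'$ within $\delta$ of $\mathrm{step}(y,\alpha)$. These steps form one batch. Select the smallest $a$ with $\lVert x'-y\rVert\ge r/4$, or the largest $a$ if there is none. Let $g=(y-x')/\alpha$ and $v'=v-ag$, and pass to $(A',x',v')$. Stop and output $x'$ once $A'\ge\bar A$.

Throughout, $A'\le3\bar A$ and $\alpha\ge a_0^2/(3\bar A)$. We choose $\delta\le r/16$ so that
\[
\delta'=\delta\bigl(3\bar A/a_0^2+L\bigr)\quad\text{satisfies}\quad9\bar AR\,\delta'\le r^2/64 .
\]
Consider the potential $E=A(\Phi(x)-\Phi(x^*))+\frac12\lVert v-x^*\rVert^2$. Initially $E\le R^2$. We show by induction that $E\le R^2$ at the start of every iteration. Given this bound, $\lVert v-x^*\rVert\le2R$, and both $x$ and $y$ are within $2R\sqrt L$ of $x^*$.

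\paragraph{The selected step lies inside the ball.} Let $\ell(a)$ be the length of the unconstrained proximal step with center $y$ and parameter $\alpha$, and let $\ell(0)=0$. The exact ball step has length $\min\{\ell(a),r\}$.

The proximal displacement is $1$-Lipschitz in $y$. As a function of $\alpha$, it is Lipschitz with constant $\lVert\nabla\Phi(y)\rVert\le2RL^{3/2}$. Also $\lVert\mathrm dy/\mathrm da\rVert\le\lVert v-x\rVert/A\le4RL^{3/2}$ and $0\le\mathrm d\alpha/\mathrm da\le1$. So $\ell$ is $6RL^{3/2}$-Lipschitz, and it changes by at most $r/8$ between neighboring grid points.

The selected $a$ therefore has $\ell(a)\le3r/8+\delta<r$. The ball constraint is inactive, and we obtain
\[
\lVert x'-y\rVert\le r/2,\qquad\lVert g-\nabla\Phi(x')\rVert\le\delta(1/\alpha+L)\le\delta'.
\]

\paragraph{The potential decreases.} Let $w=(Ax+ax^*)/A'$. Then $w-x'=\frac a{A'}(x^*-v)+\alpha g$, which has norm at most $3R$. By convexity,
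\[
A\Phi(x)+a\Phi(x^*)\ge A'\Phi(w)\ge A'\Phi(x')+a\ip g{x^*-v}+a^2\lVert g\rVert^2-r^2/64 .
\]
On the other hand,
\[
\tfrac12\lVert v'-x^*\rVert^2-\tfrac12\lVert v-x^*\rVert^2=a\ip g{x^*-v}+\tfrac12a^2\lVert g\rVert^2 .
\]
Write $q=a/A'$, so that $a\lVert g\rVert=\lVert x'-y\rVert/q$. The new potential $E'$ satisfies
\[
E-E'\ge\frac{\lVert x'-y\rVert^2}{2q^2}-\frac{r^2}{64}.
\]
In every iteration except the last, $\lVert x'-y\rVert\ge r/4$, and hence $E-E'\ge r^2/(64q^2)$. This completes the induction. After the last iteration $E'\le2R^2$, so strong convexity gives $\lVert x'-x^*\rVert\le2R/\sqrt{\bar A}=\theta$.

\paragraph{The number of iterations.} If $n$ iterations pass without stopping, then
\[
\sum_{i\le n}q_i^{-2}\le\frac{64R^2}{r^2},\qquad\sum_{i\le n}q_i\le\log(L\bar A),
\]
where the second bound uses $q\le\log(A'/A)$. H\"older's inequality gives
\[
n\le\Bigl(\sum_iq_i\Bigr)^{2/3}\Bigl(\sum_iq_i^{-2}\Bigr)^{1/3}\le\Bigl(\frac{8R}r\log(L\bar A)\Bigr)^{2/3}.\qedhere
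\]
\end{proof}

\subsection{Sampling and estimating the normalizing constant}

\begin{proof}[Proof of Theorem~\ref{t:ub}]
Consider one of the $N$ copies in Algorithm~\ref{alg}, and write $t=t_J$. Choose $\zeta$ in Lemma~\ref{l:ball} so that the total failure probability of the ball steps is at most $\eta$. Outside an event of probability $(J+1)\eta$, all ball steps succeed and Lemma~\ref{l:stable} holds at $t_1,\dots,t_J$.

In that case the value of $R$ is valid at level $0$ by \eqref{e:start}. It is valid at level $j\ge1$ because $\theta+3SG\sqrt{t_j}\le4SG\sqrt{t_j}$. Since $\sigma_{t_j}\ge\frac12\sqrt{t_j}$, we have $R/r=\cO(G\Lambda^{3/2})$ and $\log(2LR/\theta)=\cO(\Lambda)$. Summing over the levels gives $\cO(G^{2/3}\Lambda^{8/3})$ rounds. All parameters in Lemma~\ref{l:ball} are polynomially bounded. A copy that would exceed these budgets is stopped and given an arbitrary output.

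\paragraph{Each copy is close to $\rho_t$.} On the successful event, $|\phi(0)-\phi_t(0)|\le c_K\theta=\eta$. By Lemma~\ref{l:finite}, we can couple $\phi_t(0)$ with $Y\sim\rho_t$ so that $\E|\phi_t(0)-Y|\le\eta$. The total variation distance between $N(x,\eta I)$ and $N(y,\eta I)$ is at most $|x-y|/\sqrt\eta$. So $X_i$ is within $(J+1)\eta+2\sqrt\eta$ of $Y+\sqrt\eta\,W_i$ in total variation.

Translating $\rho_t$ by a vector $v$ changes it in total variation by at most $|v|\,\E|Y+\nabla f_t(Y)|\le C|v|(\sqrt d+G)$. Hence $X_i$ is within $C\sqrt\eta\,dG$ of $\rho_t$. This is at most $\ep/(10N)$ when $C_0$ is large. At a total cost of $\ep/10$, we may assume that the $X_i$ are independent samples from $\rho_t$.

\paragraph{Resampling.} Let $\bar w=\mathrm d\rho/\mathrm d\rho_t$, which is proportional to $e^{f_t-f}$. Since $t\le G^{-2}$, Lemma~\ref{l:last} gives $\E\,\bar w(X_i)^2\le10$. For a Borel set $B$, let
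\[
p_B=\frac{\sum_i\bar w(X_i)1_B(X_i)}{\sum_i\bar w(X_i)}\in[0,1].
\]
With exact weights, the output lies in $B$ with probability $\E p_B$, and
\[
|\E p_B-\rho(B)|=\Bigl|\E\Bigl[p_B\Bigl(1-\frac1N\sum_i\bar w(X_i)\Bigr)\Bigr]\Bigr|\le\sqrt{\frac{10}N}\le\frac\ep{10}.
\]
For fixed $x$, the variable $f(e^{-t}x+\sigma_tW)$ has variance at most $G^2$. One round of polynomial size therefore estimates all the $f_t(X_i)$ to within $\ep/10$, with failure probability $\ep/10$. Such errors change the selection rule by at most $e^{\ep/5}-1\le\ep/4$ in total variation. The errors add up to less than $\ep$, which proves part~1.

\paragraph{The normalizing constant.} We use path sampling \cite{GM98}. Let $\rho^{(s)}\propto e^{-sf}\gamma$. Then
\[
\log Z=\frac d2\log(2\pi)-\int_0^1\E_{\rho^{(s)}}f\ud s,
\]
and $\E_{\rho^{(s)}}f^2\le G^2(2d+G^2)$ by Lemma~\ref{l:tools}. Draw $n=\lceil CG^2(d+G^2)/\ep^2\rceil$ independent uniform values $s_i\in[0,1]$. In parallel, sample from each $\rho^{(s_i)}$ by part~1, with error $1/(10n)$. By Chebyshev's inequality, the average of $f$ over these samples is within $\ep/2$ of the integral with probability at least $3/4$. This proves part~2.
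\end{proof}

\section{Proof of the Lower Bound}\label{a:lb}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
\textbf{Part 1.} The slopes in \eqref{e:h} are $g+\sum_lp_lv_l$, which have norm at most $1$. The objective is strongly concave, so its maximizer $(g_0,p_0)$ is unique and continuous in $y$, and $\nabla h(y)$ is the corresponding slope. At any feasible $(g,p)$, the objective is at most
\[
h(y)-\tfrac D2|g-g_0|^2-\tfrac18|p-p_0|^2 .
\]
Add $\ip{g+\sum_lp_lv_l}w$ and maximize without constraints. This gives the stated inequality. The same argument applies to $h'$.

\medskip\noindent\textbf{Part 2.} At $y^*$, the coefficient of each $p_l$ is negative and $\ip g{y^*}\le2D^2\tau=D/24$. Since $h$ is $1$-Lipschitz, it is at most $D/24+D/5\le D/4$ on the stated ball. Taking $p_D=1$ gives $h'\ge D-\frac18$.

\medskip\noindent\textbf{Part 3.} Let $h_j$ be defined as in \eqref{e:h}, but with only the variables $p_l$ and the constraints $|\ip g{v_l}|\le\tau$ for $l\le j$. Let $g_j(y)$ be its optimal $g$. Let $P_j$ be the projection onto the orthogonal complement of $v_1,\dots,v_j$. Call $y$ \emph{$j$-typical} if
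\[
|\ip{v_l}y|\le\tau|P_{j-1}y|\ \text{ for all }l\ge j,\qquad|\ip{v_l}{g_j(y)}|<\tau\ \text{ for all }l>j .
\]
We claim that if $y$ is $j$-typical, then $h=h_j$ near $y$ and $h(y)\ge D/2$.

For any $y$, let $\vartheta\ge0$ be a Lagrange multiplier of the constraint $|g|+\sum_lp_l\le1$ in the program for $h_j(y)$. Multipliers exist because the program is strictly feasible. The optimality condition for $p_j$ gives $\vartheta\ge\ip{v_j}y+2D-j-\frac14$. Projecting the optimality condition for $g$ by $P_j$ gives $|P_j(y-Dg)|\le\vartheta$, so $\vartheta\ge|P_jy|-D$.

Extend the maximizer by $p_l=0$ for $l>j$. It then satisfies the optimality conditions for $h(y)$, provided that for all $l>j$ we have $|\ip{v_l}{g_j(y)}|<\tau$ and
\begin{equation}\label{e:kkt}
\ip{v_l}y+2D-l<\max\Bigl\{\ip{v_j}y+2D-j-\tfrac14,\ |P_jy|-D\Bigr\}.
\end{equation}
These conditions are open in $y$. So it suffices to check \eqref{e:kkt} at a $j$-typical point. Put $s=|P_{j-1}y|$, and note that $|P_jy|\ge s/2$.
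\begin{itemize}
\item If $\tau s\le\frac14$, the left side of \eqref{e:kkt} is at most $2D-j-\frac34$, and the right side is at least $2D-j-\frac12$. Taking $p_j=1$ gives $h_j(y)\ge D-\frac38$.
\item If $\tau s>\frac14$, then $s>12D$. The left side is at most $\tau s+2D<s/2-D$. Taking $g=P_jy/|P_jy|$ gives $h_j(y)\ge s/2-D/2\ge D$.
\end{itemize}
This proves the claim. For $j<D$, the same argument with $v_D$ replaced by $0$ shows that $h'=h_j$ near $y$.

Now consider an auxiliary run in which round $j$ is answered using $\beta h_j\circ F+u$. If the output is a point, regard it as a query of round $D$. Given the random bits, $F$ and $u$, the queries of round $j$ depend only on $v_1,\dots,v_{j-1}$.

Given $v_1,\dots,v_i$, each later $v_l$ is uniform on the unit sphere of a subspace of dimension at least $k/2$. Its inner product with a fixed vector of norm at most $1$ has absolute value at least $\tau$ with probability at most $2e^{-k\tau^2/4}$. Apply this with $i=j-1$ to the first typicality condition, and with $i=j$ to the second. Outside an event of probability
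\[
4D^2Q\,e^{-k\tau^2/4}\le0.01,
\]
the point $F(x)$ is $j$-typical for every query $x$ of every round $j$. By the claim, locality and induction on the rounds, both real runs then coincide with the auxiliary run. The claim for $j=D$ gives the statement about the output.
\end{proof}

We will use the following small-ball estimate. If $B\subset\R^k$ is a ball of radius at least $1$ whose center has norm at most $4D$, then
\begin{equation}\label{e:small}
\gamma(B)\ge e^{-8D^2}\,\gamma\bigl([-k^{-1/2},k^{-1/2}]^k\bigr)\ge e^{-k}\bigl(0.48/\sqrt k\bigr)^k\ge e^{-k\log k}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:embed}]
By our assumptions, $d\ge4D^3$ and $2k\log k\le d/1000$. For $q\in\R^k$, let $B_q$ be the symmetric part of $\sum_iq_iA_i$. The Sudakov--Fernique inequality gives $\E\sup_{|q|=1}\lVert\sum_iq_iA_i\rVert\le\sqrt k+2\sqrt d$. By Gaussian concentration, with probability at least $0.99$,
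\begin{equation}\label{e:norm}
\lVert B_q\rVert\le4\sqrt d\,|q|\quad\text{for all }q .
\end{equation}
We first show that \eqref{e:norm} implies part 1. We treat $f$; the proof for $f'$ is identical.

\paragraph{Convexity.} For $x\ne0$, write $\hat x=x/|x|$ and $\Pi=I-\hat x\hat x^\top$. Direct calculation gives
\begin{align}
\nabla\ip qF&=\sqrt{D/d}\,\bigl(2B_q\hat x-(\hat x^\top B_q\hat x)\hat x\bigr),\label{e:grad}\\
\nabla^2\ip qF&=\sqrt{D/d}\;|x|^{-1}\,\Pi\bigl(2B_q-(\hat x^\top B_q\hat x)I\bigr)\Pi .\notag
\end{align}
Note that $12\beta\sqrt D=G/2$ and $\nabla^2u=\frac G{2|x|}\Pi$. So for $|q|\le1$, the function $\beta\ip qF+u$ has gradient of norm at most $G$ and Hessian between $0$ and $\frac G{|x|}I$ away from the origin. By continuity, it is convex and $G$-Lipschitz on $\R^d$. By Lemma~\ref{l:chain}, $f$ is a maximum of such functions plus constants, so it is convex and $G$-Lipschitz too. It is even because $F$ and $u$ are.

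\paragraph{Covariance.} Let $X\sim\rho$ and $V(x)=\frac12|x|^2+f(x)$, and fix a unit vector $e$. Lemma~\ref{l:tools} gives $\Cov(\rho)\preceq I$. On each line that avoids the origin, $V$ has a Lipschitz derivative. Integrating by parts along the lines parallel to $e$ and using Cauchy--Schwarz, we get
\[
1=\bigl(\E[\ip eX\,\partial_eV]\bigr)^2\le\E\ip eX^2\cdot\E(\partial_eV)^2=\E\ip eX^2\cdot\E\,\partial_e^2V .
\]
It remains to show that $\E\,\partial_e^2V\le3$. By Lemma~\ref{l:chain} and the Hessian bound above, almost everywhere
\[
\partial_e^2V\le1+\frac G{|x|}+\beta\,(\partial_eF)^\top M\,\partial_eF .
\]
The middle term has mean at most $1$ by Lemma~\ref{l:tools}. For a fixed unit vector $q$, the same lemma, \eqref{e:norm} and \eqref{e:grad} give
\[
\E\ip q{\partial_eF(X)}^2\le\frac Dd\Bigl(8\,\E\ip{B_qe}{\hat X}^2+32d\,\E\ip e{\hat X}^2\Bigr)\le\frac{800D}d .
\]
The matrix $M$ does not depend on $x$, and $\tr M=k/D+4D\le2k/D$. Summing over its eigenvectors and using \eqref{e:budget}, the last term has mean at most
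\[
\frac{1600\,\beta k}d\le\frac{1600}{24\cdot192}\cdot\frac{G^2}d\le1 .
\]
This proves part 1.

\paragraph{Mass near $y^*$.} Under $\nu$, the direction $\hat X$ is uniform and independent of $|X|$. By Lemma~\ref{l:tools}, $R_0=\E_\nu|X|$ lies in $[\sqrt d/2,\sqrt d]$, and $\bigl||X|-R_0\bigr|\le2$ with probability at least $3/4$. Call a unit vector $\theta$ \emph{good} if $|F(R_0\theta)-y^*|\le D/10$. If $\theta$ is good and $|s-R_0|\le2$, then by homogeneity
\[
|F(s\theta)-y^*|\le\frac D{10}+\frac4{\sqrt d}\cdot3D^{3/2}\le\frac D5 .
\]
So it suffices to show that the fraction $\Sigma$ of good directions is at least $\frac12e^{-k\log k}$.

Condition on the $v_l$. For fixed $\theta$, the vector $(\theta^\top A_i\theta)_i$ is standard Gaussian. The direction $\theta$ is good exactly when this vector lies in a certain ball to which \eqref{e:small} applies. Thus $p=\E\Sigma\ge e^{-k\log k}$.

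The vectors for $\theta$ and $\theta'$ have correlation $\varrho=\ip\theta{\theta'}^2$. By Gaussian hypercontractivity, both directions are good with probability at most $p^{2/(1+\varrho)}\le p^2e^{2\varrho k\log k}$. For independent uniform $\theta,\theta'$, the even moments of $\sqrt d\,\ip\theta{\theta'}$ are at most those of a standard Gaussian. Hence
\[
\frac{\E\Sigma^2}{p^2}\le\Bigl(1-\frac{4k\log k}d\Bigr)^{-1/2}\le1.002 .
\]
By Chebyshev's inequality, $\Sigma\ge p/2$ with probability at least $0.99$. This proves part 2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lb}]
For part 1, take $F(x)=\sqrt D\,(x_1,\dots,x_k)$, $u=0$ and $\nu=\gamma$. This is possible because $k\le G^{4/3}\le d$. The functions $f$ and $f'$ are convex and $G$-Lipschitz, and \eqref{e:small} gives the mass bound in Lemma~\ref{l:embed}(2). For part 2, take \eqref{e:features}.

In both cases, with probability at least $0.98$, the two instances satisfy the promise and the mass bound holds. On this event, Lemma~\ref{l:chain}(2) gives
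\[
\E_\nu\,e^{-\beta h\circ F}\ge\tfrac38e^{-k\log k-\beta D/4},\qquad\E_\nu\,e^{-\beta h'\circ F}\le e^{-\beta D/2}.
\]
The set $\{h\circ F\ge D/2\}$ contributes at most $e^{-\beta D/2}$ to the first expectation. Let $Z'$ be the normalizing constant for $f'$. By \eqref{e:budget},
\[
\rho\{h\circ F\ge D/2\}\le\tfrac83e^{-k\log k}\le0.01,\qquad Z/Z'\ge\tfrac38e^{k\log k}>4 .
\]
Suppose an algorithm uses at most $D-1$ rounds. If it samples within total variation $1/2$, then its output satisfies $h(F(x))<D/2$ with probability at least $0.98\cdot0.49$. If it estimates normalizing constants within a factor $2$ with probability $3/4$, then its outputs on $f$ and $f'$ differ with probability at least $0.98\cdot\frac12$. Both conclusions contradict Lemma~\ref{l:chain}(3).
\end{proof}

\section{Tools and Auxiliary Lemmas}

\begin{theorem}[{Dimensional reduction, \cite[Theorem 4]{ADG20}}]\label{t:adg}
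Let $m>0$, and let $V:\R^d\to\R$ be positive, smooth and convex. Suppose that $V$ and its first and second derivatives grow at most exponentially. Let $\xi$ consist of $d$ independent white noises on $\R^2$. Then the equation $(m^2-\Delta)\varphi+\nabla V(\varphi)=\xi$ has a continuous solution $\varphi:\R^2\to\R^d$, measurable with respect to $\xi$, such that for every $z\in\R^2$ the vector $\varphi(z)$ has density proportional to
\[
\exp\Bigl(-4\pi\Bigl(\frac{m^2}2|y|^2+V(y)\Bigr)\Bigr).
\]
\end{theorem}

\begin{lemma}\label{l:tools}
Let $u:\R^d\to\R$ be convex and $G$-Lipschitz, and let $X$ have law proportional to $e^{-u}\gamma$.
\begin{enumerate}
\item Every $1$-Lipschitz $g$ satisfies $\operatorname{Var}g(X)\le1$ and $\E e^{s(g(X)-\E g(X))}\le e^{s^2/2}$ for all $s\in\R$.
\item $\E|X|^2\le2d+G^2$.
\item Suppose that $u$ is even and $d\ge\max\{4G^2,1000\}$. Then $0.7\sqrt d\le\E|X|\le\sqrt d$ and $G\,\E|X|^{-1}\le1$. Moreover, $\E\ip w{\hat X}^2\le5|w|^2/d$ for every $w$, where $\hat X=X/|X|$.
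\end{enumerate}
\end{lemma}

\begin{proof}
Part 1 consists of the Poincar\'e and concentration inequalities for $1$-strongly log-concave measures \cite{BGL14}.

Integration by parts gives $\E|X|^2+\E\ip X{\nabla u(X)}=d$. Since $|\ip x{\nabla u(x)}|\le\frac12|x|^2+\frac12G^2$, part 2 follows.

In part 3, $X$ is centered, so $\E|X|^2\le d$ by part 1. The same identity then gives $\E|X|^2\ge d-G\sqrt d\ge d/2$. Hence $(\E|X|)^2\ge d/2-1\ge0.49d$. By concentration, $\Pr(|X|\le\sqrt d/2)\le e^{-d/50}\le1/d$. Therefore
\[
\E\ip w{\hat X}^2\le\frac4d\,\E\ip wX^2+\frac{|w|^2}d\le\frac{5|w|^2}d .
\]
Finally, integrating the vector field $x/|x|$ by parts gives $(d-1)\E|X|^{-1}\le\E|X|+G\le\frac32\sqrt d$. Since $G\le\sqrt d/2$, we obtain $G\,\E|X|^{-1}\le1$.
\end{proof}

\end{document}
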